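\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}[equation]{Theorem}
\numberwithin{equation}{section}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\be{{\mathbf e}}
\def\fm{{\mathfrak m}}
\def\fl#1{\lfloor #1\rfloor}
\def\an#1{\langle #1\rangle}

\begin{document}
\title[James numbers and $v_1$-periodic homotopy of $SU(n)$]
{James numbers and the $v_1$-periodic homotopy groups of $SU(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{James numbers, Stiefel manifolds, special unitary groups, $v_1$-periodicity, Stirling numbers}

\begin{abstract}
We determine the $p$-part of every complex James number, stable or unstable, for every prime $p\ge5$. It always equals the lower bound given by $K$-theory. Consequently, for every $k\ge n$, the $v_1$-periodic group $v_1^{-1}\pi_{2k}(SU(n);p)$ is isomorphic to a quotient of the actual group $\pi_{2k}(SU(n))$.
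\end{abstract}
\maketitle

\section{Main result}\label{intro}

Let $p$ be an odd prime, let $q=2(p-1)$, and write $\nu(-)$ for the exponent of $p$. For $k\ge n\ge1$, put
$$\be(k,n)=\min(\nu(j!\,S(k,j)):\ j\ge n),$$
where $S(k,j)$ is the Stirling number of the second kind. Davis \cite{D1} proved that $v_1^{-1}\pi_{2k}(SU(n);p)\cong\Z/p^{\be(k,n)}$. By \cite{DM2}, this group occurs in an actual homotopy group of $SU(n)$ of sufficiently large dimension. This is how the estimates of \cite{DS}, and the exact $2$-primary maxima of \cite{D3}, produce elements of large order.

Whether the group occurs in $\pi_{2k}(SU(n))$ itself is tied to an older problem. In 1958, James \cite{Ja} defined $U(N,r)$ to be the least positive degree of a composite
$$S^{2N-1}\to U(N)/U(N-r)\to S^{2N-1}.$$
Let $W=U(k+1)/U(n)$. In the exact sequence
\begin{equation}\label{seq}
\pi_{2k+1}(U(k+1))\to\pi_{2k+1}(W)\to\pi_{2k}(SU(n))\to0,
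\end{equation}
the Bott generator goes to a class $\beta$ of degree $k!$ on $S^{2k+1}$. Hence $\pi_{2k}(SU(n))$ has a cyclic quotient of order $k!/U(k+1,k+1-n)$. It is known from $K$-theory (\cite{Lu}, \cite{CK3}) that
\begin{equation}\label{bound}
\nu(U(k+1,k+1-n))\ge\nu(k!)-\be(k,n).
\end{equation}

There is also a stable problem. For a virtual complex bundle $\xi$ over $\C P^d$, let $T(\xi)$ be the Thom spectrum, shifted to have bottom cell $S^0$. The \emph{codegree} of $\xi$ is the least positive degree on $S^0$ of a map $T(\xi)\to S^0$. It is the order of the attaching map
$$\delta_\xi:\Sigma^{-1}(T(\xi)/S^0)\to S^0.$$
The codegrees of the multiples $\lambda H$ of the Hopf bundle are the stable James numbers. Here the $K$-theory bound is the least integer $c=c(\lambda,d)$ for which $p^c(\log(1+x)/x)^\lambda$ is $p$-integral through $x^d$.

Atiyah and Todd \cite{AT} and Adams and Walker \cite{AW} determined when $U(N,r)=1$. Further values were found by Sigrist \cite{Si} and \=Oshima \cite{Os}, among others. The work closest to ours is that of Crabb and Knapp \cite{CK1,CK2,CK3}, who showed that the $K$-theory bounds are attained in many cases; see also \cite[\S6]{D2}. The bounds have since been expected to be sharp at odd primes, but as far as we know this had not been proved for any prime. The numbers continue to arise, for example in \cite{BF} and \cite{DH}.

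Our main theorem determines all of them up to powers of $2$ and $3$.

\begin{thm}\label{main} Let $p\ge5$.
\begin{enumerate}
\item[a.] If $k\ge n\ge1$, then $\nu(U(k+1,k+1-n))=\nu(k!)-\be(k,n)$.
\item[b.] If $\lambda\in\Z$ and $d\ge0$, then the $p$-part of the codegree of $\lambda H$ over $\C P^d$ is $p^{c(\lambda,d)}$.
\end{enumerate}
\end{thm}

The remaining number $U(N,N)$ is $(N-1)!$, by Bott's theorem.

\begin{cor} Let $p\ge5$ and $k\ge n\ge2$. Then $\pi_{2k}(SU(n))$ maps onto $\Z/p^{\be(k,n)}$. In particular, if $s=n-1+\nu(\fl{n/p}!)$ and $k\equiv n-1$ mod $(p-1)p^{s-1}$, then $\pi_{2k}(SU(n))$ contains an element of order $p^s$.
\end{cor}
\noindent The first statement follows from (\ref{seq}). The second uses the estimate of \cite{DS} and the periodicity of $\be(-,n)$ described in \cite[\S1]{D2}.

Our estimates are too weak for $p=2$ and $3$, and we prove nothing at those primes. Nor do we address whether $\pi_*(SU(n))$ has elements of larger order than the $v_1$-periodic ones.

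From now on $p\ge5$ and spectra are $p$-local. Let $\ell$ be the Adams summand of connective $K$-theory, so that $\ell_*=\Z_{(p)}[v_1]$. Fix a primitive root $r$ mod $p^2$, and let $\theta:\ell\to\Sigma^q\ell$ satisfy $v_1\theta=\psi^r-1$. Let $J$ be the fiber of $\theta$, and $C$ the fiber of the unit $S^0\to J$. Put
$$\Gamma(i)=2\sum_{h\ge1}\Bigl\lfloor\frac i{p^hq-2}\Bigr\rfloor$$
for $i\ge0$, and $\Gamma(i)=0$ for $i<0$. Since $p^hq-2\ge p^{h-1}(pq-2)$, we have
\begin{equation}\label{gamma}
q\,\Gamma(i)\le\gamma i\quad(i\ge0),\qquad\text{where }\gamma=\frac{2p}{p^2-p-1}\le\frac{10}{19}.
\end{equation}

Part (b) of Theorem \ref{main} is a consequence of the next two theorems, which are proved in Sections \ref{filsec} and \ref{vansec}. Part (a) is proved in Section \ref{unsec}. We write $t=\fl{d/(p-1)}$ and $L=\fl{\log_pt}$.

\begin{thm}\label{fil} If $t\ge p^2-p$, then $p^{c(\lambda,d)}\delta_{\lambda H}$ has Adams filtration at least $\Gamma(qt-1)+L+2$.
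\end{thm}

\begin{thm}\label{van} Let $X$ be a finite spectrum.
\begin{enumerate}
\item[i.] Suppose $V$ is a $(b-1)$-connected spectrum and $\dim X\le i+b$. Then every map $X\to C\wedge V$ of Adams filtration at least $\Gamma(i)$ is null.
\item[ii.] Suppose the cells of $X$ have dimensions in $\{q,2q,\ldots,tq\}$, with $t\ge1$. If a map $\Sigma^{-1}X\to S^0$ has Adams filtration at least $\Gamma(qt-1)+L+2$ and becomes null in $J$, then it is null.
\end{enumerate}
\end{thm}

The plan of comparing codegrees with $J$-theory by means of Adams filtration goes back to Crabb and Knapp. That $J$ detects elements of high filtration is also a familiar principle (\cite{DM1}, \cite{Go}). We prove Theorem \ref{van} because we need explicit constants that do not depend on the number of cells. The main new points are Theorem \ref{fil} and the desuspension in Section \ref{unsec}.

\begin{proof}[Proof that Theorems \ref{fil} and \ref{van} imply Theorem \ref{main}(b)]
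Write $T=T(\lambda H)$, $\delta=\delta_{\lambda H}$, $c=c(\lambda,d)$, and $x=H-1$. By the Chern character, a map $T\to S^0$ of degree $D$ pulls $1\in K(S^0)$ back to $D(\log(1+x)/x)^\lambda$ times the Thom class. Hence $\nu(D)\ge c$.

Conversely, the rational map $T\to S^0_\Q$ of degree $p^c$ has $p$-integral image in $K$-theory, and hence in the summand $\ell^0(T)$. This class is annihilated by $\theta$, because $\ell^*(T)$ is torsion-free. It therefore lifts to a map $T\to J$ of degree $p^c$, and so $p^c\delta$ becomes null in $J$.

Like every stunted complex projective spectrum, $T$ splits according to the dimensions of its cells mod $q$. We may replace it by the summand with cells in dimensions $0,q,\ldots,tq$. The first element of $\pi_*(C)$ in a dimension congruent to $-1$ mod $q$ is $\alpha_1\beta_1^{p-1}$, in dimension $(p^2-p)q-1$ (\cite[\S4.4]{Ra}). Thus $p^c\delta=0$ if $t<p^2-p$. For larger $t$, apply Theorems \ref{fil} and \ref{van}(ii).
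\end{proof}

An example shows what has to be proved in Theorem \ref{fil}. Let $p=5$, $t=30$, and $\lambda=1+5^u$. The filtration required is $18$.
\begin{center}
\begin{tabular}{l|cccc}
$u$&$5$&$15$&$25$&$30$\\
\hline
$c=c(\lambda,d)$&$26$&$16$&$6$&$2$\\
obvious filtration $c+1$ of $p^c\delta$&$27$&$17$&$7$&$3$\\
filtration given by Lemma \ref{types}&$30$&$30$&$30$&$31$
\end{tabular}
\end{center}
The obvious bound suffices only when $c$ is large. We show that when $c$ is small, $\lambda$ must be $p$-adically close to an integer $a$ with $0\le a\le c$. The $p$th power map of $\C P^\infty$ then supplies the missing filtration for $aH$, and the congruence carries it over to $\lambda H$.

\section{Proof of Theorem \ref{fil}}\label{filsec}

Let $S^0=A_0\leftarrow A_1\leftarrow\cdots$ be a minimal mod $p$ Adams resolution, and let $A_\infty=*$. We use three standard facts (\cite[\S\S2.3, 3.4]{Ra}). The group $\pi_0(A_s)$ maps isomorphically onto $p^s\pi_0(S^0)$. There are compatible pairings $A_s\wedge A_{s'}\to A_{s+s'}$. Finally, by the vanishing line,
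\begin{equation}\label{edge}
\pi_i(A_s)=0\quad\text{for odd }i<qs-1.
\end{equation}

For $0\le c<F\le\infty$, say that a virtual bundle $\xi$ over $\C P^d$ has \emph{type} $(c,F)$ if some map $T(\xi)\to A_c/A_F$ restricts to a generator of $\pi_0(A_c/A_F)$. In that case $p^c\delta_\xi$ lifts to $A_F$, so it has Adams filtration at least $F$.

We write $H^p$ for the $p$th tensor power of $H$. Its Euler class is used below in the manner of \cite{St}.

\begin{lem}\label{types}\quad
\begin{enumerate}
\item[i.] Every $\xi$ has type $(c,c+1)$, the zero bundle has type $(c,\infty)$, and $H-H^p$ has type $(1,\infty)$.
\item[ii.] If $\xi$ and $\xi'$ have types $(c,F)$ and $(c',F')$, then $\xi+\xi'$ has type $(c+c',\min(F+c',F'+c))$.
\item[iii.] Let $\an h=(p^h-1)/(p-1)$. For $a\ge1$ and $h,b\ge0$, the bundle $aH$ has type $(ah+b,\ a\an h+(b+1)p^h)$.
\item[iv.] If $\nu(\mu)\ge u\ge L$, then $\mu H$ has type $(0,u-L+1)$.
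\end{enumerate}
\end{lem}

\begin{proof}
(i) The first claim holds because $A_c/A_{c+1}$ is a wedge of Eilenberg--Mac\,Lane spectra, and the second because $T(0)$ retracts onto $S^0$. The fiberwise map $z\mapsto z^{\otimes p}$ gives a map $T(H-H^p)\to T(0)\to S^0$ of degree $p$, and this lifts to $A_1$.

(ii) Compose the diagonal $T(\xi+\xi')\to T(\xi)\wedge T(\xi')$ with the given maps and the pairing.

(iii) We claim that if $aH$ has type $(c,F)$ with $F$ finite, then $aH^p$ has type $(c,pF)$. Granting this, $aH=a(H-H^p)+aH^p$ has type $(c+a,pF+a)$. Start from type $(b,b+1)$ and repeat $h$ times.

To prove the claim, let $g:T(aH)\to A_c/A_F$ be given, and put $m=(p-1)F$. By (\ref{edge}), the composite $\partial g:T(aH)\to\Sigma A_F$ factors through the quotient $Q$ of $T(aH)$ by its cells of dimension less than $2m$. Now $Q$ is the $2d$-skeleton of $\Sigma^{2m}T((a+m)H)$, and the collapse map is the one induced by the zero section of $mH$.

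Let $\psi:T(aH^p)\to T(aH)$ cover a self-map of $\C P^d$ classifying $H^p$. The composite of $\psi$ with the zero section factors through the $m$ zero sections
$$T(aH^p)\to\Sigma^2T((a+1)H^p)\to\cdots\to\Sigma^{2m}T((a+m)H^p).$$
Each of these is zero in mod $p$ cohomology, since $p$ divides the Euler class of $H^p$. All cells are even-dimensional, so the same holds after passing to $2d$-skeleta. Thus $T(aH^p)\to Q$ has Adams filtration at least $m$, and $\partial g\psi$ lifts to $\Sigma A_{F+m}=\Sigma A_{pF}$. Therefore $g\psi$ lifts to $A_c/A_{pF}$. Any lift restricts to a generator of the cyclic group $\pi_0(A_c/A_{pF})$.

(iv) A bundle $\xi$ has type $(0,F)$ exactly when its Thom class $U$ survives to $E_F$ in the Adams spectral sequence for $[T(\xi),S^0]_*$. The case $u=L$ is in (i). If $p^{L+1}$ divides $\mu$, then the total Steenrod power of $U$ is $(1+c_1(H)^{p-1})^\mu U=U$, since $p^{L+1}>t$. This gives type $(0,2)$.

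The spectral sequences for the multiples of $\xi$ are paired, the pairings are commutative and associative from $E_2$ on, and the differentials are derivations. So if $U$ survives to $E_F$ with $F\ge2$, then $d_F(U^p)=0$, and $p\xi$ has type $(0,F+1)$. The result follows by induction on $u$.
\end{proof}

For the rest of this section, $c=c(\lambda,d)$ and $t\ge p^2-p$. Let $t'$ be the largest integer with $t'+\fl{\log_pt'}\le t-L$. Then $t-2L\le t'\le t$.

\begin{lem}\label{arith} There is an integer $a$ with $0\le a\le c$ and $\nu(\lambda-a)\ge t-c-L$. If $a>0$ and $c=ah+b$ with $0\le b<a$, then
$$a\an h+(b+1)p^h\ge\tfrac23(t'+1).$$
\end{lem}

\begin{proof}
Let $f(y)=\sum_{i\ge0}p^{-i}y^{\an i}$. The Artin--Hasse substitution $1+x=\exp(\sum_i s^{p^i}/p^i)$ is a $p$-integral change of variable, and it makes $\log(1+x)/x$ a unit multiple of $f(s^{p-1})$. Hence $p^cf(y)^\lambda$ is $p$-integral through $y^t$. Put
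$$w=f(pz)=1+z+p^{p-1}z^{p+1}+\cdots,\qquad w^\lambda=\sum w_jz^j.$$
Then $\nu(w_j)\ge\max(0,j-c)$ for $j\le t$.

Let $u=t-c-L$. If $u\le0$, take $a=0$. Otherwise let $g=\sum_{j\le t}w_jz^j$. The series
$$wg'-\lambda w'g=\sum_{i\ge0,\ j\le t}(j-\lambda\an i)\,p^{\an i-i}w_j\,z^{\an i+j-1}$$
is divisible by $z^t$, so it is the sum of the terms with $\an i+j\ge t+1$. Such a term has valuation at least $t+1-c-i\ge u$ if $i\le L+1$. It has valuation at least $\an{L+2}-L-2\ge t-L\ge u$ if $i\ge L+2$. Thus $wg'=\lambda w'g$ in $(\Z/p^u)[z]$.

Since $w\equiv1+z$ mod $p$, the powers of $w$ form a basis of this ring, and $w'$ is a unit. Writing $g=\sum g_iw^i$, we obtain $(i-\lambda)g_i=0$ for all $i$. The reduction of $g$ mod $p$ is a nonzero polynomial, of some degree $a\le c$. Then $g_a$ is a unit, and so $\nu(\lambda-a)\ge u$.

Now suppose $a>0$. In
$$w^\lambda-w^a=w^a\sum_{i\ge1}\tbinom{\lambda-a}i(w-1)^i,$$
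the coefficient of $z^j$ has valuation at least $u-\fl{\log_pj}$. This is at least $j-c$ when $1\le j\le t'$. Therefore
\begin{equation}\label{int}
p^cf(y)^a\text{ is $p$-integral through }y^{t'}.
\end{equation}

For $0\le B\le a$, the coefficient of $y^{a\an h+Bp^h}$ in $f(y)^a$ is the sum of $p^{-(i_1+\cdots+i_a)}$ over the solutions of $\sum\an{i_m}=a\an h+Bp^h$. We have $\an i\ge\an h+(i-h)p^h$, with equality just for $i=h$ and $h+1$. So $\sum i_m\le ah+B$, with equality for exactly $\binom aB$ solutions. Since $\an i\equiv i$ mod $(p-1)$, the other solutions have $\sum i_m\le ah+B-(p-1)$. If $\nu\binom aB\le2$, the coefficient therefore has valuation $\nu\binom aB-ah-B$. By (\ref{int}),
\begin{equation}\label{B}
t'<a\an h+Bp^h\quad\text{if }\ \nu\tbinom aB\le2\ \text{ and }\ \nu\tbinom aB<B-b.
\end{equation}

Let $l=\fl{\log_pa}$ and $l'=\min(l,2)$. Take $B$ to be the least multiple of $p^{l-l'}$ exceeding $b+l'$, or $B=a$ if that is smaller. Counting carries gives $\nu\binom aB\le l'$ in the first case, and $\binom aB=1$ in the second. So (\ref{B}) applies. Moreover
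$$B-b-1\le l'+p^{l-l'}-1\le\tfrac12(a/p+1).$$
Put $\Phi=a\an h+(b+1)p^h$. Since $a\le c$, we have $h\ge1$, and so $\Phi\ge(a/p+1)p^h$. Hence $t'+1\le\Phi+(B-b-1)p^h\le\frac32\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fil}]
Take $a$ as in Lemma \ref{arith}. By Lemma \ref{types}, $aH$ has type $(c,\Phi)$ with $\Phi\ge\frac23(t'+1)$, where $\Phi=\infty$ if $a=0$. Also $(\lambda-a)H$ has type $(0,\max(1,t-c-2L+1))$. So $\lambda H$ has type $(c,F)$ with
$$F\ge\min(\Phi,\,t-2L+1)\ge\tfrac23(t'+1)\ge\tfrac23(t-2L+1).$$
The middle inequality uses $t+1\ge6L$.

We need $F>\Gamma(qt-1)+L+1$. By (\ref{gamma}) this holds if $8t>133L+19$. For $t\ge p^2-p$, that is true unless $p=5$ and $25\le t\le35$. In those cases, for $t$ in $[25,28]$, $[29,33]$, $[34,35]$ respectively, $\Gamma(qt-1)+L+2$ equals $16$, $18$, $20$. We have $t'\ge22$, $25$, $30$, and so $F\ge16$, $18$, $21$.
\end{proof}

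\section{Proof of Theorem \ref{van}}\label{vansec}

We work with modules over the commutative ring spectrum $\ell$. Call a module \emph{elementary} if it is a locally finite wedge of suspensions of $H\F_p$. Let $\fm=(p,v_1)\subset\ell_*$ and $\rho=r^{p-1}$. Write $\pi_*(\ell\wedge\ell)\otimes\Q=\Q[u,v]$, where $u$ and $v$ are the images of $v_1$ from the left and right factors. We use the following known result.

\begin{prop}\label{kane} $($\cite{Ka}, \cite[\S3]{SW}; compare \cite[III.17]{Ad}$)$ The left $\ell$-module $\ell\wedge\ell$ is the wedge of an elementary module and a module with torsion-free homotopy. The homotopy of the latter is
$$\bigoplus_{m\ge0}\fm^{\nu(m!)}g_m,\qquad\text{where }g_m=\frac1{p^m\,m!}\prod_{i=0}^{m-1}(v-\rho^iu).$$
\end{prop}

\begin{lem}\label{lC} The $\ell$-module $\ell\wedge C$ is a wedge of modules $N$, each with the following property. For some $h\ge1$, $N$ is $(p^hq-3)$-connected and has a filtration with $h$ elementary quotients.
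\end{lem}

\begin{proof}
The module $\Sigma^2\ell\wedge C$ is the cofiber of
$$\Theta=1\wedge\theta:\ P=\ell\wedge(\ell/S^0)\longrightarrow P'=\Sigma^q\ell\wedge\ell.$$
For a module $M$, let $h_*M=\pi_*(H\F_p\wedge_\ell M)$. This is a module over the exterior algebra $E$ on $Q_0$ and $Q_1$. As $H\F_p=\ell/(p,v_1)$ is self-dual up to suspension, module maps to or from an elementary module correspond bijectively to $E$-homomorphisms on $h_*$.

In terms of the conjugate Milnor generators,
$$h_*(\ell\wedge\ell)=H_*(\ell;\F_p)=\bigoplus_{i=0}^{p-1}\zeta_1^iR,\qquad R=\F_p[\zeta_1^p,\zeta_2,\ldots]\otimes\Lambda[\bar\tau_2,\bar\tau_3,\ldots],$$
and this is a splitting of $E$-modules. The map $\theta$ is detected by $\mathcal P^1$, so $\theta_*$ is a unit times $\partial/\partial\zeta_1$. Thus $h_*\Theta$ is the direct sum of an isomorphism and a zero map of $E$-modules. It is an isomorphism below degree $pq$, so $C$ is $(pq-3)$-connected.

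Split each of these $E$-modules into a free module and one annihilated by $Q_0Q_1$, compatibly with the isomorphism. By the bijection above, the free parts are realized by elementary wedge summands of $P$ and $P'$. Let $P_0$ and $P_0'$ be the complementary summands. The off-diagonal components of $\Theta$ vanish on $h_*$ and so are null. The component between the elementary summands is the sum of an equivalence and a null map. Hence the cofiber of $\Theta$ is the wedge of an elementary module, for which we take $h=1$, and the cofiber $M$ of $P_0\to P_0'$.

By Proposition \ref{kane}, the torsion of $\pi_*P$ injects into $Q_0Q_1h_*P$. Since $Q_0Q_1h_*P_0=0$, we get $\pi_*P_0=\pi_*P/\text{torsion}$, and likewise for $P'$. On these groups $\Theta$ sends $g(u,v)$ to $(g(u,\rho v)-g(u,v))/v$. In particular
$$\Theta g_m=\frac{\rho^m-1}{pm}\,g_{m-1},$$
and the coefficient is a unit. Therefore
$$\pi_*M\cong\bigoplus_{m\ge1}\Sigma^{qm}\,\fm^{\nu((m-1)!)}/\fm^{\nu(m!)}.$$

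The ring $\ell_*$ has global dimension $2$. So, by the universal coefficient spectral sequence, if two modules have homotopy only in even degrees, then every $\ell_*$-homomorphism between their homotopy groups is realized by a map. Taking telescopes of maps that realize the projections, we split $M$ according to the displayed sum. In the same way we realize the $\fm$-adic filtration of the $m$th summand, which has $\nu(m)$ elementary quotients. This summand is zero unless $p$ divides $m$, and it begins in degree $qm\ge p^{\nu(m)}q$. Take $h=\nu(m)$.
\end{proof}

Let $I$ be the fiber of $S^0\to H\F_p$, and let $I^g$ be its $g$th smash power. Call a spectrum $Y$ \emph{$(g,i)$-null} if
$$\pi_j(I^g\wedge Y\wedge V)\to\pi_j(Y\wedge V)$$
is zero for all $j\le i$ and all connective $V$. An $H\F_p$-module is $(1,i)$-null, and an $i$-connected spectrum is $(0,i)$-null. The property passes to wedges. Since $I$ is connective, an extension of a $(g,i)$-null spectrum by a $(g',i)$-null spectrum is $(g+g',i)$-null.

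\begin{proof}[Proof of Theorem \ref{van}(i)]
By Spanier--Whitehead duality, it suffices to show that $C$ is $(\Gamma(i),i)$-null. For $s\ge1$, the spectrum $\ell\wedge C^{\wedge s}$ is a wedge of products $N_1\wedge_\ell\cdots\wedge_\ell N_s$ of the modules in Lemma \ref{lC}. Let $h$ be the least of the integers attached to the factors of such a product. The product then has a filtration whose $h$ quotients are $H\F_p$-modules, and it has no homotopy below degree $s(p^hq-2)$.

Hence $\ell\wedge C^{\wedge s}$ is $(n_s,i)$-null, where $n_s$ is the number of $h\ge1$ with $s(p^hq-2)\le i$. It follows that $J\wedge C^{\wedge s}$ is $(2n_s,i)$-null. Now use the cofiber sequences
$$C^{\wedge(s+1)}\to C^{\wedge s}\to J\wedge C^{\wedge s}.$$
The spectrum $C^{\wedge s}$ is $i$-connected for large $s$, and $\sum_{s\ge1}2n_s=\Gamma(i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{van}(ii)]
Let $Y$ be the dual of $X$. Then $\ell\wedge Y$ is a wedge of even suspensions of $\ell$, and its Adams spectral sequence collapses at $E_2$. So the map $\pi_*(I^s\wedge\ell\wedge Y)\to\ell_*Y$ has image $\fm^s\ell_*Y$, and its kernel maps to zero in $\pi_*(I^{s-1}\wedge\ell\wedge Y)$.

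Let $\Lambda$ be $H_*(\ell\wedge Y;\Z_{(p)})$ modulo torsion. Then
$$\Lambda=\Z_{(p)}[v_1/p]\otimes H_*(Y;\Z_{(p)}),\qquad \fm^s\ell_*Y=\ell_*Y\cap p^s\Lambda.$$
The operation $\theta$ sends $(v_1/p)^i$ to a unit times $i\,(v_1/p)^{i-1}$, and only exponents $1\le i\le t$ occur in $\Lambda_0$. Consequently, for $y\in\ell_0Y$ and $s\ge L$,
\begin{equation}\label{loss}
\theta y\in\fm^s\ell_*Y\quad\text{implies}\quad y\in\fm^{s-L}\ell_*Y.
\end{equation}

Let $F=\Gamma(qt-1)+L+2$, and lift the given map to $x\in\pi_{-1}(I^F\wedge Y)$. Since $\ell_{-1}Y=0$, the image of $x$ in $\pi_{-1}(I^{F-1}\wedge\ell\wedge Y)$ is zero. So its image in $\pi_{-1}(I^{F-1}\wedge J\wedge Y)$ is the boundary of some $z\in\pi_{-q}(I^{F-1}\wedge\ell\wedge Y)$.

As $x$ is zero in $J_{-1}Y$, the image of $z$ in $\ell_{-q}Y$ is $\theta y$ for some $y$. By (\ref{loss}), $y$ lifts to $\tilde y\in\pi_0(I^{F-1-L}\wedge\ell\wedge Y)$, and then $z$ and $\theta\tilde y$ agree one stage lower. Thus $x$ maps to zero in $\pi_{-1}(I^{F-2-L}\wedge J\wedge Y)$. This means that the given map factors through a map $\Sigma^{-1}X\to C$ of filtration at least $\Gamma(qt-1)$, which is null by part (i).
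\end{proof}

\section{Proof of Theorem \ref{main}(a)}\label{unsec}

Let $W=U(k+1)/U(n)$ and $e=\be(k,n)$. By Atiyah duality, $\C P_n^k$ is dual to a suspension of $T(-(k+1)H)$ over $\C P^{k-n}$. The substitution $x=\exp(u)-1$ in a residue shows that the coefficient of $x^{k-j}$ in $(1+x)^{-1}(\log(1+x)/x)^{-k-1}$ is $j!\,S(k,j)/k!$. Hence $c(-k-1,k-n)=\nu(k!)-e$, and Theorem \ref{main}(b) gives
\begin{equation}\label{stable}
\operatorname{im}\bigl(\pi^s_{2k}(\C P_n^k)_{(p)}\to\pi_{2k}^s(S^{2k})_{(p)}\bigr)=p^{\nu(k!)-e}\Z_{(p)}.
\end{equation}

We pass from here to $W$ by Weiss calculus. For $a\in\Z$ and $a\le b\le\infty$, let $B_a^b$ be the stunted $p$-local $B\Sigma_p$ with cells in dimensions $qi-1$ and $qi$ for $a\le i\le b$. Put
$$b_h=2p^h(n+1)-2h-1.$$
The next proposition collects known results; compare \cite{Ar2}.

\begin{prop}\label{tower} There are $p$-local fiber sequences $W_{h+1}\to W_h\to\Omega^\infty D_h$, with $W_0=W$, on which complex conjugation acts. The space $W_h$ and the spectrum $D_h$ have no homotopy below degree $b_h$. Each $D_h$ has a filtration, preserved by conjugation, with quotients $D_h(m)$ for $n\le m\le k$. Moreover:
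\begin{enumerate}
\item[i.] $D_0\simeq\Sigma\C P_n^k$, compatibly with the projections of $W$ and $\Sigma\C P_n^k$ to $S^{2k+1}$;
\item[ii.] $D_1(m)\simeq\Sigma^{2m}B_{m+1}^\infty$, and conjugation acts on its homology by $(-1)^{m+1}$;
\item[iii.] $D_2(m)$ begins in degree $2p^2(m+1)-5$, and its mod $p$ cohomology is free over $E$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F_i(V)=U(V\oplus\C^i)/U(V)$, so that $W=F_{k+1-n}(\C^n)$. The unitary Weiss tower \cite{We} preserves the fiber sequences
$$F_{i-1}(V)\to F_i(V)\to S(V\oplus\C^i),$$
and it is natural for conjugation. The Weiss tower of the sphere $S(V\oplus\C^i)$ is its Goodwillie tower (\cite{We}, \cite{Ar1}), which converges.

By Arone and Mahowald \cite{AM}, the Goodwillie layers of $S^{2m+1}$ are $p$-locally trivial except in degrees $p^h$. The layer $D_h(m)$ in degree $p^h$ begins in dimension $2p^h(m+1)-2h-1$, and for $h=1,2$ it is as stated in (ii) and (iii). Conjugation has degree $(-1)^{m+1}$ on $S^{2m+1}$, and so acts by that sign on the homology of the layer.

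Let $W_h$ be the fiber of the map from $W$ to stage $p^h-1$ of its tower, and let $D_h$ be the spectrum of the layer in degree $p^h$. The inclusion $\Sigma\C P_n^k\to W$ induces a map to $D_0$ of degree $\pm1$ on each cell, which gives (i).
\end{proof}

Part (i) and (\ref{stable}) give the inequality (\ref{bound}). If $2k+1\le b_1$, then $\pi_{2k+1}(W)\to\pi_{2k+1}(D_0)$ is onto at $p$, and equality follows. Equality also holds if $e=0$, because $\beta$ has degree $k!$. So we assume from now on that
$$k+1\ge p(n+1),\qquad e\ge1,$$
which forces $n\ge2$. Let $M=S^{2k}\cup_{p^e}e^{2k+1}$. We will show that
$$\bar\beta:M\to S^{2k+1}\xrightarrow{\ \beta\ }W$$
is null. Then $\beta$ is divisible by $p^e$, which proves the theorem.

\medskip
We factor $\bar\beta$ through a chain of the $K$-equivalences used in \cite{Th}. Recall that $v_1^{-1}\ell_*(B_a^b)$ is cyclic of order $p^{b-a+1}$ in degrees congruent to $-1$ mod $q$, and zero otherwise. The top and bottom Moore spectra of $B_a^{b+1}$ have exponent $p$. So, for dimensional reasons, multiplication by $p$ factors as
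$$B_a^{b+1}\to B_{a+1}^{b+1}\xrightarrow{\ g\ }B_a^b\to B_a^{b+1}.$$
It follows that $g$ is a $K$-equivalence and is zero in mod $p$ homology. There is also the standard map $S^{-1}\to B_{1-e}^0$ of degree one on the $(-1)$-cell. It has order $p^e$ and extends to a $K$-equivalence from the Moore spectrum.

For $x=2k+1+qb$ with $b\le0$, let $Z(x)=\Sigma^{2k+1}B_{b-e+1}^b$. Its cells lie in dimensions from $x-q(e-1)-1$ to $x$. We obtain $K$-equivalences
\begin{equation}\label{chain}
M\to Z(2k+1)\xrightarrow{\ g\ }Z(2k+1-q)\xrightarrow{\ g\ }\cdots.
\end{equation}
By the Freudenthal theorem, the part of (\ref{chain}) ending at $Z(x)$ is the double suspension of a diagram of spaces, provided $x\ge q(2e-1)+5$.

Let $x_3$ be the largest index $x$ in (\ref{chain}) that is less than $b_3$. Let $N$ be the number of $m\ge n$ with $2p^2(m+1)-5\le x_3$. Define
\begin{align*}
x_2&=x_3-q\,\Gamma(x_3-b_2)-2qN,\\
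x_1&=x_2-q\,\Gamma(x_2-b_1),\\
x_0&=x_1-q\,\Gamma(x_1-b_0).
\end{align*}

\begin{lem}\label{room} $x_0\ge q(2e-1)+5$.
\end{lem}

We postpone the proof, which is elementary.

\begin{proof}[Proof that $\bar\beta$ is null]
By Lemma \ref{room}, we may regard (\ref{chain}), as far as $Z(x_0)$, as a diagram of double suspensions. The sets of homotopy classes below are then abelian $p$-groups. Since
$$[Z(x_0),U(k+1)]=K^1(Z(x_0))\cong K^1(M)=[M,U(k+1)],$$
the map $\bar\beta$ extends to $f:Z(x_0)\to U(k+1)\to W$. Conjugation acts on $f$ as it does on the Bott generator, by $\epsilon=(-1)^{k+1}$.

\emph{The layer $D_0$.} By (\ref{stable}), the image of $\beta$ in the torsion-free group $\ell_{2k+1}(D_0)$ is divisible by $p^e$. So the image of $f$ is zero in
$$[Z(x_0),v_1^{-1}\ell\wedge D_0]\cong[M,v_1^{-1}\ell\wedge D_0].$$
The reduced integral cohomology of $Z(x_0)$ lies in odd degrees. Hence $\ell^*(Z(x_0))$ lies in odd degrees and has no $v_1$-torsion. Also $\ell\wedge D_0$ is a wedge of odd suspensions of $\ell$. It follows that the image of $f$ is zero in $[Z(x_0),\ell\wedge D_0]$, and then in $[Z(x_0),J\wedge D_0]$.

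Thus $Z(x_0)\to D_0$ lifts to $C\wedge D_0$. By Theorem \ref{van}(i), it becomes null on $Z(x_1)$. So the restriction of $f$ to $Z(x_1)$ lifts to a map $f_1:Z(x_1)\to W_1$. By averaging, we may assume that conjugation acts on $f_1$ by $\epsilon$.

\emph{The layer $D_1$.} The image of $f_1$ lies in the summand $D_1^\epsilon$ on which conjugation acts by $\epsilon$. This summand is built from the $D_1(m)$ with $m\equiv k$ mod $2$. Its integral homology, and hence its $\ell$-homology, lies in degrees congruent to $2k-1$ mod $4$. So $J_*(D_1^\epsilon)$ lies in degrees congruent to $2k-1$ or $2k-2$ mod $4$.

The cells of $Z(x_1)$ have dimensions congruent to $2k$ or $2k+1$ mod $4$. Therefore $[Z(x_1),J\wedge D_1^\epsilon]=0$. By Theorem \ref{van}(i) again, the restriction of $f_1$ to $Z(x_2)$ lifts to $f_2:Z(x_2)\to W_2$.

\emph{The layer $D_2$.} By Proposition \ref{tower}(iii), the cohomology of $\ell\wedge D_2(m)$ is free over the Steenrod algebra, so $\ell\wedge D_2(m)$ is an $H\F_p$-module. All but at most $N$ of these spectra are $x_3$-connected. Hence $J\wedge D_2$ is $(2N,x_3)$-null. By the proof of Theorem \ref{van}(i), $C\wedge D_2$ is $(\Gamma(x_3-b_2),x_3)$-null.

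So every map $Z(x_2)\to D_2$ becomes null on $Z(x_3)$, and the restriction of $f_2$ to $Z(x_3)$ lifts to $W_3$. This lift is null because $x_3<b_3$. Since $\bar\beta$ factors through it, $\bar\beta$ is null.
\end{proof}

\begin{proof}[Proof of Lemma \ref{room}]
Let $\kappa=\min(n-2,\fl{\log_p\frac{k-1}{p-1}})$. We first show that
\begin{equation}\label{ebound}
e\le\nu((n-1)!)+\kappa+1.
\end{equation}
The polynomial $\phi(x)=\sum_{j<n}j!\,S(k,j)\binom xj=\sum_{i=1}^{n-1}\phi_ix^i$ has integer coefficients, and $\phi(x)\equiv x^k$ mod $p^e$ for all integers $x$. Taking $x=1$ shows that some $\phi_i$ is a unit. As $e\le\nu(k!)\le k$, all values of $\phi(px)$ and of $\phi(rx)-r^k\phi(x)$ are divisible by $p^e$. These polynomials have degree less than $n$, so their coefficients have valuation at least $e-\nu((n-1)!)$. Thus
$$e-\nu((n-1)!)\le\min(i,\nu(r^{k-i}-1))\le\kappa+1,$$
which is (\ref{ebound}). Since $\nu((n-1)!)\le(n-2)/(p-1)$, we obtain
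$$q(2e-1)+5\le4n-3+q(2\kappa+1).$$

Put $\sigma=1-\gamma$ and $\alpha=\min(\sigma^2,\sigma-2/q)$. Then $\alpha>2/9$ if $p=5$, and $\alpha>3/7$ if $p\ge7$. Define $X$ by
$$x_2-b_1=q(X-n-1).$$
We will see below that $X\ge n+1$. Given this, (\ref{gamma}) shows that $x_1\ge b_1$ and
$$x_0\ge b_0+\sigma(b_1-b_0)+\sigma^2(x_2-b_1)\ge4n+1+q\alpha X,$$
where we used $b_0=2n+1$ and $b_1-b_0=q(n+1)-2$. So it suffices to have
\begin{equation}\label{need}
\alpha X+4/q\ge2\kappa+1.
\end{equation}
This holds in particular whenever $X\ge9\kappa+3$.

\emph{Case 1: $x_3\ge b_2$.} Here $N\le1+(x_3-b_2)/(2p^2)$. Since $\sigma-q/p^2>0.15$, we get
$$X\ge(p+1)(n+1)-\tfrac94+0.15\,(x_3-b_2)/q,$$
which exceeds $n+1$. Recall that $n+1\ge\kappa+3$. If $x_3\ge b_3-q$, then $(x_3-b_2)/q\ge25(n+1)-\frac54$, and $X\ge9(n+1)-1\ge9\kappa+3$. Otherwise $x_3=2k+1>qp^\kappa$. As $b_2/q<\frac{25}{24}(p+1)(n+1)$, we then have
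$$X\ge5(n+1)-\tfrac94+0.15\cdot5^\kappa\ge9\kappa+3.$$

\emph{Case 2: $x_3<b_2$.} Here $x_2=x_3=2k+1$ and $X=(k-n+1)/(p-1)$. From $k+1\ge p(n+1)$ we get
$$X\ge n+1\ge3\qquad\text{and}\qquad X>\frac{k+2}p\ge(p-1)p^{\kappa-1}+\frac3p.$$
These imply (\ref{need}), except when $p=5$, $\kappa=1$, and $3\le n\le10$.

In those cases let $i=x_1-b_0$. Then $i\ge8n+6$ and $x_0=2n+1+i-8\Gamma(i)$. The number $i-8\Gamma(i)$ is at least $22$ for $i\ge30$, and at least $38$ for $i\ge54$. If $n\le5$, then $e\le2$ by (\ref{ebound}), and $x_0\ge29$. If $6\le n\le10$, then $e\le3$ and $x_0\ge51$. In both ranges $x_0\ge8(2e-1)+5$.
\end{proof}

\end{document}
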